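\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\pr}{{\bf P}}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\co}{{\cal O}}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\pf}[1]{\noindent{\bf #1 }}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{mlem}[defi]{Main Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE Landau's Theorem over Semi-abelian Varieties\\[2mm]
and Complete Hyperbolicity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\setcounter{section}{-1}
\section{Introduction}

Picard's theorem has a finite form, due to Landau and Schottky, which bounds a function on the unit disc omitting $0$ and $1$ in terms of its value at the origin. Bloch expected every theorem on entire curves to have such a form. The finite form is the stronger one, since it controls the Kobayashi metric. On a noncompact variety the absence of entire curves does not.

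Entire curves are best understood in semi-abelian varieties. Lang's conjecture that they meet every ample divisor $D$ of an abelian variety $A$ was proved by Siu and Yeung (\cite{SY}), and extended to the semi-abelian case by Noguchi (\cite{No}). Dethloff and Lu (\cite{DL}) obtained these results, and big Picard analogues, from logarithmic jet metrics. They also pointed out that $A\setminus D$ need not fall under the usual criterion for hyperbolic embedding, because $D$ may contain translates of abelian subvarieties. The Second Main Theorem with truncation at level one, and its consequences for ramified covers, are due to Yamanoi (\cite{Y1}) and to Noguchi, Winkelmann and Yamanoi (\cite{NWY1}, \cite{NWY2}); see also Cadorel, Deng and Yamanoi (\cite{CDY}). These are asymptotic statements about one curve at a time.

For discs, Green (\cite{Gr}) treated the case in which $D$ contains no translate. Yamanoi proved that $A\setminus D$ is always Kobayashi hyperbolic (\cite{Y3}), and that subvarieties of abelian and semi-abelian varieties are hyperbolic modulo their special sets (\cite{Y2}, \cite{Y4}).

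In this paper we prove an inequality for discs which holds on every variety finite over a semi-abelian variety. The disc may meet the divisor, and each intersection point is counted once. For an ample divisor $D\subset A$ it reads
$$|f'(0)|^2\ \le\ C\Big(1+\#f^{-1}(D)+\log^+\frac1{{\rm dist}(f(0),\Sigma)}\Big)$$
for all holomorphic maps $f$ from the unit disc to $A$. Here $\Sigma$ is the union of the translates of nonzero abelian subvarieties contained in $D$, and $C$ does not depend on $f$. The general statement is Theorem \ref{main}. It is at once a Landau theorem and a truncated Second Main Theorem without exceptional radii, and its orders of magnitude are optimal.

As a consequence, Brody's theorem holds in its strongest form for the complement of a Cartier divisor in such a variety: {\it if it contains no entire curve, it is complete hyperbolic} (Theorem \ref{complete}). In particular $A\setminus D$ is complete hyperbolic for every ample $D$. As far as we know, these statements are new even for abelian varieties. The usual route to completeness is not available here: we give a smooth ample $D$ for which $A\setminus D$ is hyperbolically embedded in no projective compactification.

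Our constants are not effective, and we do not recover the sharp coefficient of the counting function known for entire curves. Nor do we settle the conjectures of Green--Griffiths and of Griffiths for general varieties. They were recently proved for surfaces by Guo, Hou and Xie (\cite{GHX1}, \cite{GHX2}).

The difficulty with discs is that they may satisfy a differential equation approximately, so that the terms at the origin in Jensen's formula are uncontrolled. Section 1 contains the estimates needed to rescale a sequence of counterexamples in the manner of Brody (\cite{Br}). In section 2 we pass to subharmonic limits, as Eremenko and Sodin did in \cite{ES}, and divide out all functions whose limit is $-\infty$. The approximate equations then become exact equations in a differential field. The elements of this field are no longer functions and have no zeros to count. We recover a product formula from harmonic measure on lemniscate domains, and then the zeros from non-archimedean Taylor series. Measures on valuations with a product formula are the subject of \cite{BDHS}, and are used for entire curves in \cite{GHX2}. In section 3 we show that the limit field cannot exist. There we use arguments of Ax (\cite{Ax}) and Kolchin (\cite{Kol}), and the idea from \cite{Y1}, \cite{NWY2} that tangencies are negligible because they occur in codimension two. The results are stated and deduced in section 4.

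\section{Discs over semi-abelian varieties}

\subsection{The setup}

Let $G$ be a semi-abelian variety, given by
$$0\to(\C^*)^\ell\to G\to A\to0 .$$
Let $\bar G$ be the associated $(\pr^1)^\ell$-bundle over $A$, and $S=\bar G\setminus G$. We write $\g$ for the Lie algebra of $G$ and $q$ for its projection to that of $A$. The group $G$ is a fiber product of the $\C^*$-bundles of $\ell$ flat unitary line bundles on $A$. The logarithms of their norms are homomorphisms $\tau_j:G\to\R$. We also regard them as real linear forms on $\g$. On $\ker q=\C^\ell$ they are the real parts of the coordinates.

The following data are fixed throughout.
\begin{itemize}
\item An integral projective variety $X$, possibly singular, and a finite morphism $\pi:X\to\bar G$, not necessarily surjective, with $X^\circ=\pi^{-1}(G)\ne\emptyset$.
\item An effective Cartier divisor $D$ on $X$, possibly zero.
\item A Zariski closed set $\Sigma\subsetneq X$ which contains $X\setminus X^\circ$, and which contains every entire curve in $X^\circ$ that omits $D$ or lies in $D$.
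\end{itemize}
Entire curves are nonconstant by definition. Every variety finite over $G$ is of the form $X^\circ$, by Zariski's Main Theorem.

Put $\chi(t)=\log(e^t+e^{-t})$. Give $\co(S)$ the smooth metric in which the canonical section has norm $\exp(-\sum\chi(\tau_j))$. Let $M$ be an ample line bundle on $A$ with a metric of translation invariant curvature. Then $\co(S)\otimes M$ is ample on $\bar G$. Let $L$ be the pullback to $X$ of its $m$-th power, with the induced metric. We take $m$ so large that $L$ is very ample and that ${\cal I}_\Sigma\otimes L$, $L(-\pi^*S)$ and $L(-D-\pi^*S)$ are globally generated. Lengths on $X$ are measured with the Fubini--Study form $\omega_X$ of $L$.

Choose generating sections $\sigma_i$ of ${\cal I}_\Sigma\otimes L$, scaled so that
$$\lambda=-\log\max_i\|\sigma_i\|\ \ge1 .$$
This is a continuous function $X\to[1,\infty]$, comparable to $1+\log^+(1/{\rm dist}(\cdot,\Sigma))$. Since $\Sigma\supset\pi^{-1}(S)$, the Nullstellensatz gives
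\begin{equation}\label{tau}
|\tau_j\circ\pi|\le C\lambda .
\end{equation}

Let $\Delta_R=\{|z|<R\}$ and $\Delta=\Delta_1$. For a holomorphic map $f:\Delta_R\to X^\circ$ write $\pi\circ f=\exp\tilde f$, and put
$$u=\tilde f':\Delta_R\to\g,\qquad p_f=|u|+|qu|^2,\qquad n_f=\#f^{-1}(D).$$
The points of $f^{-1}(D)$ are counted without multiplicity. The hermitian norm on $\g$ is arbitrary, and the one on the Lie algebra of $A$ is that given by the curvature of $M$. The subharmonic function
\begin{equation}\label{phi}
\varphi_f(z)=m\sum_j\Big(\chi(\tau_j\tilde f(z))-\chi(\tau_j\tilde f(0))\Big)+m\,|q\tilde f(z)-q\tilde f(0)|^2
\end{equation}
is a potential for the curvature of $f^*L$. So $f^*L$ has a holomorphic frame of norm $e^{-\varphi_f}$. In this frame a section $s\in H^0(X,L)$ becomes a holomorphic function $s_f$, with
\begin{equation}\label{frame}
\log|s_f|=\varphi_f+\log\|s\|\circ f .
\end{equation}

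\subsection{Two estimates}

\begin{lem}\label{gron}
Let $f:\Delta_R\to X^\circ$ be holomorphic, let $c\ge0$, and assume that $\Lambda=\lambda(f(0))+c$ is finite. If $p_f\le b\,(\lambda\circ f+c)$ on $\Delta_R$, then for $r<r'<R$ we have
$$p_f\le C(b,r,r')\,\Lambda\quad\mbox{on }\Delta_r .$$
\end{lem}

\pf{Proof} From $|\chi'|\le1$ and the Cauchy--Schwarz inequality,
$$|\varphi_f(te^{i\theta})|\le C(1+t)\int_0^tp_f(se^{i\theta})\,ds .$$
By (\ref{frame}), $\varphi_f-\lambda\circ f$ is subharmonic. Hence the mean $I(t)$ of $\lambda\circ f+c$ over $|z|=t$ satisfies
$$I(t)\le\Lambda+Cb(1+r')\int_0^tI(s)\,ds\qquad(t\le r').$$
Gronwall's lemma gives $I(r')\le\Lambda e^{Cb(1+r')r'}$. The function $p_f$ is nonnegative and subharmonic, with mean at most $bI(r')$ over $|z|=r'$. The assertion follows from Poisson's formula. \qed

\begin{lem}\label{fin}
Let $\rho:Y\to Y'$ be a finite morphism of projective varieties. There is a constant $C$ such that $|f'(0)|\le C(1+\sup_\Delta|(\rho\circ f)'|)$ for all holomorphic $f:\Delta\to Y$.
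\end{lem}

\pf{Proof} Each point of $Y'$ has a neighborhood whose preimage is a disjoint union of open sets, each lying in a unit coordinate ball of the ambient projective space. By compactness there is $\varepsilon>0$ such that $f$ maps the disc of radius $\varepsilon/(1+\sup|(\rho\circ f)'|)$ into one such ball. Now apply Cauchy's inequality. \qed

The invariant vector fields of $G$ extend to $\bar G$, so $|(\pi\circ f)'|\le C|u|$ in a metric on $\bar G$. Thus a bound $p_f\le\Lambda$ on a disc, with $\Lambda\ge1$, gives on every smaller concentric disc
\begin{equation}\label{lip}
|f'|_{\omega_X}\le C\Lambda,\qquad|d\varphi_f|\le C\Lambda ,
\end{equation}
where $C$ depends on the two radii.

\section{The limit of a sequence of discs}

\subsection{The differential field}

\begin{defi}\label{adm}
A sequence of holomorphic maps $f_\nu:\Delta_{R_\nu}\to X^\circ$ with $R_\nu\to\infty$ is called admissible if there are numbers $\Lambda_\nu\to\infty$ such that
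\begin{itemize}
\item[a)] $p_{f_\nu}(0)\ge\Lambda_\nu$, and for each $r$ we have $p_{f_\nu}\le C_r\Lambda_\nu$ on $\Delta_r$ for large $\nu$;
\item[b)] $\lambda(f_\nu(0))\le\Lambda_\nu$ and $n_{f_\nu}=o(\Lambda_\nu)$.
\end{itemize}
\end{defi}

Sections 2 and 3 are devoted to the following statement.

\begin{mlem}\label{ML}
There is no admissible sequence.
\end{mlem}

Assume that $(f_\nu)$ is admissible. We pass to subsequences freely, and write $\varphi_\nu=\varphi_{f_\nu}$.

By (\ref{tau}) and Definition \ref{adm}, we may assume that $\tau_j\tilde f_\nu/\Lambda_\nu$ converges locally uniformly to a harmonic function $h_j$, and that $(q\tilde f_\nu-q\tilde f_\nu(0))/\sqrt{\Lambda_\nu}$ converges to an entire map $\beta$. Then, locally uniformly,
$$\varphi_\nu/\Lambda_\nu\to\psi=m\sum_j(|h_j|-|h_j(0)|)+m|\beta|^2 .$$
If $\beta$ is constant, then by a) the vectors $u_\nu(0)/\Lambda_\nu$ accumulate at a nonzero element of $\ker q$, so some $h_j$ is nonconstant. In either case $\psi$ is bounded below, and its means over circles with a fixed center tend to infinity with the radius.

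Let $k\subset\C$ be a countable algebraically closed field over which all algebraic data of subsection 1.1 are defined. From now on we regard them as objects over $k$. Let $x_0,\dots,x_N$ be a basis of $H^0(X,L)$, and let $u_i$ be the components of $u$ in a basis of $\g$ defined over $k$. Each $x_i$ gives a sequence of holomorphic functions by (\ref{frame}), and so does each $u_i$. Let $\cal R$ be the $k$-algebra of sequences $g=(g_\nu)$ generated by these and all their derivatives. It is countable.

For $g\in\cal R$, the functions $\Lambda_\nu^{-1}\log|g_\nu|$ are subharmonic and locally uniformly bounded above. We apply the compactness theorem for such functions (\cite{Ho2}, Theorem 4.1.9) and a diagonal argument. Then for every $g$ they either tend to $-\infty$ locally uniformly, or converge in $L^1_{\rm loc}$ to a subharmonic function $U_g$ on $\C$. In the first case we put $U_g\equiv-\infty$. We have
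\begin{equation}\label{U}
U_{gh}=U_g+U_h,\qquad U_{g+h}\le\max(U_g,U_h),\qquad U_{g'}\le U_g .
\end{equation}
For the last inequality, Cauchy's inequality and Hartogs' lemma give $U_{g'}(z)\le\sup_{|\zeta-z|\le\varepsilon}U_g(\zeta)$, and one lets $\varepsilon\to0$. Since $U_{x_i}\le\psi$ and $U_{u_i}\le0$, we also get
\begin{equation}\label{Ubound}
U_g\le C_g\,\psi^+ .
\end{equation}

By (\ref{U}), the set $\p=\{g:U_g\equiv-\infty\}$ is a prime ideal stable under differentiation. Let $R={\cal R}/\p$, let $K$ be its field of fractions, and let $\delta$ be the induced derivation of $K$.

At the origin we have $\log\max_i|(\sigma_i)_{f_\nu}|\ge-\Lambda_\nu$, so some $\sigma_i$ is not in $\p$. Therefore
\begin{equation}\label{point}
x=[x_0:\dots:x_N]\in X(K)\quad\mbox{is defined and does not lie in }\Sigma .
\end{equation}
In particular $\pi(x)\in G(K)$. Let $\eta_i$ be the invariant $1$-forms dual to our basis of $\g$. The pullback of $\eta_i$ by $\pi(x)$, evaluated on $\delta$, equals $u_i$. Indeed, after clearing denominators this is an identity which holds for each $\nu$. We say that $\pi(x)$ has {\it logarithmic derivative} $u$.

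Put $D'=D$ if $x\notin D$, and $D'=0$ if $x\in D$. Then $x$ does not lie on the Cartier divisor $\partial'=D'+\pi^*S$. Let $y_1,\dots,y_{N'}\in H^0(X,L)$ generate $L(-\partial')$. They are not all in $\p$.

\subsection{The product formula}

By a valuation we mean a real valuation of $K$ which is trivial on $k$. The trivial valuation is allowed, and $v(0)=+\infty$.

\begin{prop}\label{PF}
There are finite measures $\mu'$ and $\mu''$ on the set of valuations with the following properties, where $\mu=\mu'+\mu''$.
\begin{itemize}
\item[a)] For $g\in K^*$ the function $v(g)$ is integrable and $\int v(g)\,d\mu=0$.
\item[b)] $\int\min_iv(x_i)\,d\mu=-1$.
\item[c)] For $\mu$-almost all $v$ we have $v(u_i)\ge0$, and $v(c)=0$ for all $c\in K^*$ with $\delta c=0$.
\item[d)] For $\mu'$-almost all $v$ we have $v(\delta g)\ge v(g)$ for all $g\in K$.
\item[e)] For $\mu''$-almost all $v$ we have $v\ge0$ on $R$, and $v(\delta^ly_a)\ge\min_iv(y_i)$ for all $a$ and all $l\ge0$.
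\end{itemize}
\end{prop}

\pf{Proof} {\it Choice of the domains.} Since $n_{f_\nu}=o(\Lambda_\nu)$, the functions
$$\gamma_\nu(z)=\Lambda_\nu^{-1}\sum_{a\in f_\nu^{-1}(D)}\log^+\frac1{|z-a|}$$
tend to $0$ in $L^1(\C)$. After passing to a subsequence, we can find a point $z_0$ such that $\gamma_\nu(z_0)\to0$ and $\Lambda_\nu^{-1}\log|g_\nu(z_0)|\to U_g(z_0)>-\infty$ for all $g\notin\p$. By Fubini's theorem we may also assume that there are radii $r_j\to\infty$ such that the convergence to each such $U_g$ holds in $L^1$ on the circles $\Gamma_j=\{|z-z_0|=r_j\}$. Let $T_j$ be the mean of $\psi$ over $\Gamma_j$. Then $T_j\to\infty$, and we may assume $T_j\ge1$.

Enumerate ${\cal R}\setminus\p=\{g_1,g_2,\dots\}$. Fix $j$ so large that those $x_i$ and $y_i$ which are not in $\p$ occur among $g_1,\dots,g_j$. Put $Q=g_1\cdots g_j$. For large $t$ and $\nu$, let $\Omega$ be the connected component containing $z_0$ of
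$$\{\,|z-z_0|<r_j,\ \ |Q_\nu(z)|>e^{-t\Lambda_\nu}\}.$$
Let $\omega$ be the harmonic measure of $\Omega$ at $z_0$. Write $\omega=\omega'+\omega''$, where $\omega'$ is the part carried by $\Gamma_j$. Then $\omega'$ is bounded by normalized arc length, and $\omega''$ is carried by $\{|Q_\nu|=e^{-t\Lambda_\nu}\}$.

Below, constants $C_j$ do not depend on $t$ or $\nu$. For $i\le j$ we have
\begin{equation}\label{range}
e^{-(t+C_j)\Lambda_\nu}\le|g_{i,\nu}|\le e^{C_j\Lambda_\nu}\quad\mbox{on }\bar\Omega .
\end{equation}
So for $g\in\{g_1,\dots,g_j\}$ the function
$$\ell_g=-\frac{\log|g_\nu|}{\Lambda_\nu T_j}$$
is harmonic near $\bar\Omega$, and $\int\ell_g\,d\omega=\ell_g(z_0)$. Summing these identities shows that $\omega''$ has mass at most $C_j/t$. Also, by (\ref{range}), as $\nu\to\infty$ every element of $\p$ becomes negligible on $\bar\Omega$ in comparison with $g_1,\dots,g_j$.

\medskip
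{\it Estimates.} We let first $\nu\to\infty$ and then $t\to\infty$, and $o(1)$ refers to this double limit. All elements appearing as indices of $\ell$ are understood to lie among $g_1,\dots,g_j$.

\smallskip
(1) We have $\ell_{ab}=\ell_a+\ell_b$. Uniformly on $\bar\Omega$, we have $\ell_a=\ell_b+o(1)$ if $a-b\in\p$, and $\ell_c\ge\min(\ell_a,\ell_b)-o(1)$ if $a+b-c\in\p$. Also $\ell_c\ge-o(1)$ if $c\in k^*$ or $c=u_i$.

\smallskip
(2) We have $\int\ell_g\,d\omega=-U_g(z_0)/T_j+o(1)$. For the negative part, $\int\ell_g^-\,d\omega''=o(1)$ by (\ref{range}) and the bound on the mass of $\omega''$, while $\int\ell_g^-\,d\omega'\le C_g+o(1)$ by (\ref{Ubound}). Hence $\int|\ell_g|\,d\omega\le C_g+o(1)$, with $C_g$ independent of $j$.

\smallskip
(3) By (\ref{frame}), $\min_i\ell_{x_i}=-\psi/T_j+o(1)$ uniformly on $\bar\Omega$. Since $\omega$ differs from normalized arc length on $\Gamma_j$ by at most $2C_j/t$ in total variation, $\int\min_i\ell_{x_i}\,d\omega=-1+o(1)$.

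\smallskip
(4) By (\ref{U}) and the convergence in $L^1(\Gamma_j)$, we have $\int(\ell_g-\ell_{g'})^+d\omega'=o(1)$.

\smallskip
(5) If $a'b-ab'\in\p$, then $|\ell_a-\ell_b|\le C_{a,b}/T_j+o(1)$ on $\bar\Omega$.

To see this, use the minimum modulus theorem (\cite{Le}, Chapter I, Theorem 11). It gives a circle around $z_0$, of radius between $1$ and $2$, on which $|b_\nu|\ge e^{-C\Lambda_\nu}$. Integrating $(a_\nu/b_\nu)'$ along it, we find constants $c_\nu$, with $|c_\nu|\le e^{C\Lambda_\nu}$, such that $\Lambda_\nu^{-1}\log|a_\nu-c_\nu b_\nu|\to-\infty$ uniformly on this circle. By the maximum principle and the three circles theorem, the same holds on every compact set. Evaluation at $z_0$ gives $|\log|c_\nu||\le C_{a,b}\Lambda_\nu$. Now (\ref{range}) gives $a_\nu/b_\nu=c_\nu(1+o(1))$ on $\bar\Omega$.

\smallskip
(6) If $g=y_a^{(l)}$, then $\int(\min_i\ell_{y_i}-\ell_g)^+d\omega=o(1)$.

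To see this, put $Y=\max_i|y_{i,\nu}|$. Take $z\in\bar\Omega$, and let $d(z)$ be the minimum of $1$ and the distance from $z$ to $f_\nu^{-1}(\partial')$. Consider the disc of radius $d(z)/(C_j\Lambda_\nu)$ around $z$. By (\ref{lip}), $\varphi_\nu$ varies there by at most $1$, and the disc is mapped into one of finitely many charts in which $\partial'$ has an equation $e$ with $|e|\le1$. So on this disc $Y$ is comparable to $e^{\varphi_\nu(z)}|e\circ f_\nu|$. The function $-\log|e\circ f_\nu|$ is harmonic and nonnegative on the disc, and by (\ref{range}) its value at $z$ is at most $(t+C_j)\Lambda_\nu$. By Harnack's inequality, $Y\le CY(z)$ on the disc of radius $d(z)/(C_{j,t}\Lambda_\nu^2)$. Cauchy's inequality gives
$$|g_\nu(z)|\le C_l\,\big(C_{j,t}\Lambda_\nu^2/d(z)\big)^l\,Y(z).$$
It remains to show that $\int\log(1/d)\,d\omega=o(\Lambda_\nu)$. Only points $a\in f_\nu^{-1}(D)$ with $|a-z_0|\le r_j+1$ contribute to $\log(1/d)$. For each of them, $\log((2r_j+1)/|z-a|)$ is superharmonic and is nonnegative on $\bar\Omega$. Hence
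$$\int\log(1/d)\,d\omega\le n_{f_\nu}\log(2r_j+1)+\Lambda_\nu\gamma_\nu(z_0)=o(\Lambda_\nu).$$

\medskip
{\it Passage to the limit.} For each $j$ there are finitely many estimates. Choose $t$ and $\nu$ so that all their error terms are at most $1/j$. Choose $\varepsilon_i>0$ with $\sum\varepsilon_i(C_{g_i}+1)<\infty$, and put $w_j=\sum_{i\le j}\varepsilon_i|\ell_{g_i}|$. Push the measures $w_j\omega'$ and $w_j\omega''$ forward to the compact space $\prod_i[-1/\varepsilon_i,1/\varepsilon_i]$ by
$$z\mapsto\big(\ell_{g_1}/w_j,\dots,\ell_{g_j}/w_j,0,0,\dots\big).$$
Their masses are bounded by (2). Let $\mu'$ and $\mu''$ be weak limits along a common subsequence, and denote the $i$-th coordinate by $v(g_i)$. If $\Phi$ is a continuous function of finitely many coordinates, positively homogeneous of degree one, then
$$\int\Phi(v)\,d\mu'=\lim_j\int\Phi(\ell)\,d\omega',$$
and likewise for $\mu''$.

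Each equality or inequality to be proved almost everywhere is the vanishing of a nonnegative function $\Phi$ of this kind, and there are countably many of them. By (1), almost every $v$ is a valuation of $R$, and so of $K$. Then a) follows from (2), b) from (3), c) from (1) and (5), and e) from (2) and (6). Finally (4) gives d) for $g\in R$, and the quotient rule extends it to $K$. \qed

\subsection{Elementary valuations}

We regard $\mu'$ and $\mu''$ as living on two disjoint copies of the set of valuations, and discard the null sets on which c), d) or e) fail. We speak accordingly of valuations of the first and of the second kind.

Let $v$ be of the second kind. Embed $(K,v)$ in a complete, algebraically closed, nontrivially valued field $F$. The Taylor expansion
$$g\mapsto\hat g(t)=\sum_{l\ge0}\frac{\delta^lg}{l!}\,t^l$$
is an injective ring homomorphism from $R$ to $\co_F[[t]]$, because $v\ge0$ on $R$ and $v$ is trivial on the rationals. It carries $\delta$ to $d/dt$. The series converge on the open unit disc of $F$. So we obtain the Gauss valuation $v_0(g)=\inf_lv(\delta^lg)$, and, for each $a\in F^*$ with $v(a)>0$, the order of vanishing ${\rm ord}_a\,\hat g$. These extend to valuations of $K$. Since $\hat g(0)=g$, the non-archimedean Jensen formula reads
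\begin{equation}\label{jensen}
v(g)=v_0(g)+\sum_av(a)\,{\rm ord}_a\,\hat g\qquad(g\in K^*).
\end{equation}
For $g\in R$ all terms are nonnegative, so the sum always converges absolutely.

We call $v_0$ and the ${\rm ord}_a$ the {\it elementary valuations} of $v$, with {\it weights} $1$ and $v(a)$. If $v$ is of the first kind, its only elementary valuation is $v$ itself, with weight $1$. In all cases $v$ is the weighted sum of its elementary valuations, and the weights are positive.

\begin{lem}\label{types}
Every elementary valuation $w$ is of one of the following types.
\begin{itemize}
\item[I)] $w(\delta g)\ge w(g)$ for all $g\in K$.
\item[II)] $w$ has integer values. If $w(g)\ge0$ then $w(\delta g)\ge0$, and if $w(g)>0$ then $w(\delta g)=w(g)-1$. The specialization of $x$ at $w$ lies in $X^\circ\setminus D'$.
\end{itemize}
\end{lem}

\pf{Proof} Valuations of the first kind and Gauss valuations are of type I. For $w={\rm ord}_a$ only the last statement in II needs an argument. Take $i$ with $v(y_i)$ minimal. By Proposition \ref{PF} e) we have $v_0(y_i)=v(y_i)$, so $w(y_i)=0$ by (\ref{jensen}). As $w\ge0$ on all of $H^0(X,L)$, the section $y_i$ does not vanish at the specialization of $x$. \qed

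Let $K_0$ be the set of $g\in K$ such that, for almost all $v$, we have $w(g)\ge0$ for every elementary valuation $w$ of $v$.

\begin{lem}\label{K0}
\begin{itemize}
\item[a)] $K_0$ is a subfield of $K$, stable under $\delta$ and algebraically closed in $K$. For almost all $v$, all elementary valuations of $v$ are trivial on $K_0$.
\item[b)] $K_0$ contains the $u_i$ and all constants of $K$, but $x\notin X(K_0)$.
\end{itemize}
\end{lem}

\pf{Proof for a)} Clearly $K_0$ is a ring, integrally closed in $K$. It is stable under $\delta$ by Lemma \ref{types}. If $0\ne g\in K_0$, then $v(g)\ge0$ almost everywhere, so $v(g)=0$ almost everywhere by the product formula. The weights being positive, all $w(g)$ vanish for such $v$. Hence $1/g\in K_0$. The last assertion follows because $K_0$ is countable.

\pf{Proof for b)} For the $u_i$ use Proposition \ref{PF} c) and the fact that $u_i\in R$. If $c\ne0$ is a constant, then $\hat c=c$, so c) shows that all elementary valuations vanish on $c$. Finally, if all ratios of the nonzero $x_i$ were in $K_0$, the integral in Proposition \ref{PF} b) would vanish by the product formula. \qed

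We discard a further null set, so that all elementary valuations are trivial on $K_0$. They then have centers on every projective $K_0$-variety whose function field lies in $K$.

\section{Proof of the Main Lemma}

\subsection{The closure of the limit point}

Let $X_0$ be the Zariski closure of $x$ in $X_{K_0}$, and let $P$ be that of $\pi(x)$ in $G_{K_0}$. Both are geometrically integral and of positive dimension, by Lemma \ref{K0} and the finiteness of $\pi$.

Let $\xi_i$ be the invariant vector fields dual to the $\eta_i$. Consider the derivation
$$\nabla=\delta+\sum_iu_i\xi_i$$
of the structure sheaf of $G_{K_0}$, where $\delta$ acts on the coefficients. Evaluation at $\pi(x)$ carries $\nabla$ to $\delta$. So $\nabla$ induces a derivation of $\co_P$, which on $K_0(P)\subset K$ is just $\delta$. A closed subscheme is called {\it invariant} if its ideal is stable under $\nabla$.

\begin{lem}\label{torsor}
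\begin{itemize}
\item[a)] $P$ is a torsor under a nonzero semi-abelian subvariety $B\subset G$ defined over $k$.
\item[b)] $P$ has no nonempty invariant closed subscheme other than itself.
\end{itemize}
\end{lem}

\pf{Proof for a)} The derivation $\delta$ acts on $\Omega_{K/K_0}$ by the Lie derivative. Since $\eta_i$ is closed, the Lie derivative of its pullback is $du_i$, which is zero in $\Omega_{K/K_0}$. So the kernel of $K\otimes_k\g^*\to\Omega_{K/K_0}$ is stable under $\delta\otimes1$. Its basis in reduced echelon form therefore has constant coefficients, and these lie in $K_0$. Hence the tangent space of $P$ at its generic point is spanned by a subspace of $\g\otimes K_0$. This subspace lies in the Lie algebra of the stabilizer of $P$, and has dimension $\dim P$. So $P$ is a torsor under the identity component $B$ of its stabilizer. Connected algebraic subgroups of a semi-abelian variety are semi-abelian, and by rigidity they are defined over $k$.

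\pf{Proof for b)} Suppose there is another one. In characteristic zero, the reduced irreducible components of an invariant subscheme are invariant. So there is an invariant integral subvariety $Y\subsetneq P_{\bar K_0}$. Its generic point $y$, with values in the differential field $\bar K_0(Y)$, has logarithmic derivative $u$.

Let $K'$ be the field of fractions of $\bar K\otimes_{\bar K_0}\bar K_0(Y)$, and let $C'$ be its field of constants. The point $\pi(x)-y$ has logarithmic derivative zero, so it lies in $G(C')$. Thus $\pi(x)$ has transcendence degree at most $\dim Y$ over $\bar K_0C'$. On the other hand, $\bar K$ and $C'$ are linearly disjoint over the constants of $\bar K$ (\cite{Kol}, Chapter II, \S1). These constants are algebraic over those of $K$, so they lie in $\bar K_0$. Hence the transcendence degree of $\pi(x)$ over $\bar K_0C'$ equals that over $\bar K_0$, namely $\dim P$. This is a contradiction. \qed

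Let $W^\circ$ be the normalization of $X_0\cap X^\circ_{K_0}$. It is finite and surjective over $P$. Let $E^\circ\subset W^\circ$ be the union of the ramification divisor of $W^\circ\to P$ and the preimage of $D'$. Let $H\subset P$ be the image of $E^\circ$, a reduced divisor, possibly empty. By purity of the branch locus, $W^\circ\to P$ is \'etale outside $H$. We shall prove that $E^\circ$ is empty.

First we compactify $P$. Let $T$ be the maximal torus of $B$. It is split, so $P\to P/T$ is a Zariski locally trivial $T$-bundle over a projective variety. On the generic fiber, $H$ is defined by a Laurent polynomial. Choose a smooth projective fan refining the normal fan of its Newton polytope, and let $\bar P\to P/T$ be the associated bundle of toric varieties. Then $\bar P$ is smooth and projective. It is a union of strata $P/T'$, for certain subtori $T'\subset T$. By the choice of the fan, {\it the closure $\bar H$ contains no stratum.}

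The derivation $\nabla$ commutes with translations by $T(k)$, so it preserves the weight spaces of $T$ in $\co_P$. Hence it extends to a derivation of $\co_{\bar P}$. It also induces derivations on the strata, compatible with the quotient maps $P\to P/T'$.

Let $W\supset W^\circ$ be the normalization of $\bar P$ in $K_0(X_0)$, and let $E$ be the closure of $E^\circ$ in $W$.

\subsection{Centers of elementary valuations}

\begin{lem}\label{cI}
No valuation of type I has its center on $\bar H$.
\end{lem}

\pf{Proof} If $w$ is of type I, then $w(g)>0$ implies $w(\delta g)>0$. So the closure of its center is an invariant subvariety $Y\subset\bar P$. Let $P/T'$ be the stratum containing the center. The preimage of $Y\cap(P/T')$ under $P\to P/T'$ is nonempty, closed and invariant. By Lemma \ref{torsor} b) it equals $P$. So $Y$ contains the whole stratum, and $Y\not\subset\bar H$. \qed

Let $Z\subset H$ be the closed set defined by $h=\nabla h=0$, where $h$ is a local equation of $H$. It contains the singular locus of $H$, since a derivation maps the square of an ideal into that ideal. A component of $H$ contained in $Z$ would be invariant. So, by Lemma \ref{torsor} b), $Z$ has codimension at least two in $P$.

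\begin{lem}\label{cII}
For almost all $v$, no elementary valuation of $v$ of type II has its center on $Z$.
\end{lem}

\pf{Proof} We may assume $Z\ne\emptyset$. Let $n=\dim P$, and let $\cal N$ be a very ample line bundle on $\bar P$. For $e\ge1$ and $l\ge0$ let $V_l\subset H^0(\bar P,{\cal N}^e)$ consist of the sections $s$ such that, in local trivializations, $\nabla^is$ vanishes on $\bar Z$ for all $i<l$. By Leibniz' rule this condition does not depend on the trivializations, and $V_l$ is a $K_0$-subspace. For the same reason $s\mapsto\nabla^ls|_{\bar Z}$ is a well defined $K_0$-linear map
$$V_l\to H^0(\bar Z,{\cal N}^e),$$
with kernel $V_{l+1}$. The target has dimension $O(e^{n-2})$, and $\dim V_0$ grows like $e^n$. So for large $e$ there is a nonzero $s_e\in V_{l_e}$ with $l_e\ge ce^2$, where $c>0$.

Let $a_0,a_1,\dots$ be a basis of $H^0(\bar P,{\cal N})$, and put $g_e=s_e/a_0^e\in K^*$. The order of $s_e$ at an elementary valuation $w$ is
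$$w(g_e)-e\min_iw(a_i/a_0)\ \ge0 .$$
If $w$ is of type II and centered on $Z$, this order is at least $l_e$, by Lemma \ref{types}.

Write $a_i/a_0=b_i/b_0$ with $b_i\in R$. Put $\alpha(v)=-\min_iv(a_i/a_0)$ if $v$ is of the first kind, and $\alpha(v)=v(b_0)$ if $v$ is of the second kind. This function is integrable and does not depend on $e$. In the second case each elementary valuation $w$ of $v$ is nonnegative on $R$, so $-\min_iw(a_i/a_0)\le w(b_0)$.

Let $\zeta(v)$ be the total weight of the elementary valuations of $v$ which are of type II and centered on $Z$. Summing the orders of $s_e$ with their weights gives
$$0\le\zeta(v)\le\frac{v(g_e)+e\,\alpha(v)}{l_e}.$$
By the product formula, the integral of the right hand side is $(e/l_e)\int\alpha\,d\mu$, which tends to zero. By Fatou's lemma its lower limit vanishes almost everywhere. So $\zeta=0$ outside a null set. \qed

\begin{prop}\label{nofun}
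Every regular function on $W\setminus E$ belongs to $K_0$.
\end{prop}

\pf{Proof} By the definition of $K_0$, it suffices to show that, for almost all $v$, no elementary valuation $w$ of $v$ is centered on $E$. For type I this is Lemma \ref{cI}.

Let $w$ be of type II. By Lemma \ref{types} its center lies in $W^\circ$ and not over $D'$. Suppose that it lies on the ramification divisor. By Lemma \ref{cII} we may assume that its image in $P$ is a point of $H\setminus Z$. There $\nabla h$ is a unit, so $w(h)=1$. But $H$ is smooth at this point. By Abhyankar's lemma, $W^\circ$ is then smooth at the center of $w$, and $h$ is a unit times the $r$-th power of a local equation of the ramification divisor, with $r\ge2$. This gives $w(h)\ge2$, a contradiction. \qed

\subsection{End of the proof}

The field $\bar K_0$ is countable, so we can embed it in $\C$ over $k$. We extend scalars accordingly, keeping the notation. Then $P$ is a semi-abelian variety, and Proposition \ref{nofun} gives
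\begin{equation}\label{h0}
h^0(W,\co(aE))=1\quad\mbox{for all }a\ge1 .
\end{equation}

The logarithmic canonical divisor of $\bar P$ is trivial. By the ramification formula, $K_W+(W\setminus W^\circ)$ is therefore linearly equivalent to an effective divisor supported on $E$. By (\ref{h0}), the logarithmic Kodaira dimension of $W^\circ$ is zero. Kawamata's theorem (\cite{Ka}, Theorems 26 and 27) says that a finite surjective morphism from a normal variety of logarithmic Kodaira dimension zero onto a semi-abelian variety is \'etale. So $W^\circ$ is itself a semi-abelian variety, and $W$ is an equivariant compactification of it.

Suppose $E^\circ\ne\emptyset$. Let $E'$ be the closure of $E^\circ$ in an equivariant projective resolution $W'$ of $W$, and denote its translates by $E'_a$. The map $a\mapsto\co(E'_a-E')$ is a morphism from $W^\circ$ to ${\rm Pic}^0(W')$ which preserves the origin, so it is a homomorphism. Thus $E'_a+E'_{-a}\sim2E'$. For general $a$ this gives a nonconstant rational function with poles only on $E'$, contrary to (\ref{h0}). Hence $E^\circ=\emptyset$.

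We have found a finite morphism from the semi-abelian variety $W^\circ$, of positive dimension, to $X^\circ\setminus D'$, whose image is dense in $X_0\otimes\C$. This image is covered by entire curves. They omit $D$ if $x\notin D$, and they lie in $D$ if $x\in D$. In both cases $X_0\otimes\C\subset\Sigma$. As $\Sigma$ is defined over $k$, we get $x\in\Sigma$. This contradicts (\ref{point}) and proves the Main Lemma \ref{ML}. \qed

\section{Landau's Theorem and Lang's Conjecture}

\subsection{Statement of the results}

We return to varieties over $\C$. Recall that $u$ is the derivative of $\pi\circ f$ in the invariant trivialization of $TG$, that $qu$ is its abelian part, and that $\lambda$ is comparable to $1+\log^+(1/{\rm dist}(\cdot,\Sigma))$.

\begin{theo}\label{main}
Let $\pi:X\to\bar G$ be a finite morphism and $D$ an effective Cartier divisor on $X$. Let $\Sigma\subsetneq X$ be a Zariski closed set containing $X\setminus X^\circ$ and every entire curve in $X^\circ$ which omits $D$ or lies in $D$. Then there is a constant $C$ such that every holomorphic map $f:\Delta\to X^\circ$ satisfies
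\begin{itemize}
\item[(a)] $\displaystyle|u(0)|+|qu(0)|^2\le C\big(\#f^{-1}(D)+\lambda(f(0))\big)$,
\item[(b)] $\displaystyle\sup_{\Delta_{1/2}}|f'|_{\omega_X}+\int_{\Delta_{1/2}}f^*\omega_X\le C\big(\#f^{-1}(D)+\lambda(f(0))\big)$.
\end{itemize}
\end{theo}

Such a set $\Sigma$ exists whenever $X^\circ\setminus D$ is of logarithmic general type (see \cite{CDY}); we do not use this fact.

\begin{theo}\label{complete}
Let $\pi:X\to\bar G$ be a finite morphism and $D$ an effective Cartier divisor on $X$. If $X^\circ\setminus D$ contains no entire curve, then it is complete hyperbolic.
\end{theo}

\begin{cor}\label{lang}
\begin{itemize}
\item[(a)] The complement of a divisor in a semi-abelian variety is complete hyperbolic if and only if it contains no translate of a nonzero semi-abelian subvariety.
\item[(b)] Let $D$ be an ample effective divisor in an abelian variety $A$. Then $A\setminus D$ is complete hyperbolic. More precisely, let $\Sigma$ be the Zariski closure of the union of the translates of nonzero abelian subvarieties in $D$, and let $\lambda_D=-\log\|s_D\|\ge1$ for a smooth metric on $\co(D)$. Then the Kobayashi--Royden metric satisfies
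$$\kappa_{A\setminus D}(\xi)\ \ge\ c\Big(\frac{|\xi|}{\sqrt\lambda}+\frac{|\partial\lambda_D(\xi)|}{\lambda_D}\Big),\qquad c>0 .$$
\item[(c)] Let $Y\subset\pr^N$ be a projective variety, and let $D_0,\dots,D_r$ be hypersurfaces with no common point on $Y$. If $Y\setminus\bigcup D_i$ contains no entire curve, then it is complete hyperbolic.
\end{itemize}
\end{cor}

\begin{prop}\label{ex}
Let $A=E_0\times A'$, where $E_0$ is an elliptic curve and $A'$ an abelian surface. Let $D$ be a smooth ample divisor containing $E_0\times\{0\}$.
\begin{itemize}
\item[(a)] There are maps $f:\Delta\to A\setminus D$ with $\lambda(f(0))$ arbitrarily large and $|f'(0)|^2\ge c\,\lambda(f(0))$.
\item[(b)] $A\setminus D$ is not hyperbolically embedded in any projective compactification.
\end{itemize}
\end{prop}

\noindent{\bf Remark } Such divisors exist by the Bertini theorem of \cite{KA}. Part (a) shows that the exponent of $|qu|$ in Theorem \ref{main} (a) cannot be raised. Neither can that of $|u|$, as the maps $\exp(-t\frac{1+z}{1-z})$ to $\C^*\setminus\{1\}$ show. The maps $z\mapsto\exp(tz)$ to $\C^*$, or to an elliptic curve, show that the linear dependence on $\#f^{-1}(D)$ is optimal as well.

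\subsection{Proof of Theorems \ref{main} and \ref{complete}}

\pf{Proof of Theorem \ref{main} (a)} Suppose not. Then there are maps $F_\nu:\Delta\to X^\circ$ with
$$p_{F_\nu}(0)>\nu^2\big(n_{F_\nu}+\lambda(F_\nu(0))\big).$$
Put $c_\nu=\nu\,n_{F_\nu}$. For fixed $\nu$ and any disc $f$, consider the continuous function
$$s_f=\max\Big(\frac{|u|}{\lambda\circ f+c_\nu},\ \frac{|qu|}{\sqrt{\lambda\circ f+c_\nu}}\Big).$$
Under a change of parameter it transforms like the length of a derivative. Since $p_f\le(s_f+s_f^2)(\lambda\circ f+c_\nu)$ wherever $\lambda\circ f$ is finite, we have $s_{F_\nu}(0)\to\infty$.

Let $z_\nu$ maximize $(\frac12-|z|)s_{F_\nu}(z)$ on $|z|\le\frac12$, and call the maximum $2R_\nu$. Then $R_\nu\to\infty$. The maps
$$f_\nu(z)=F_\nu\big(z_\nu+z/s_{F_\nu}(z_\nu)\big),\qquad z\in\Delta_{R_\nu},$$
satisfy $s_{f_\nu}(0)=1$ and $s_{f_\nu}\le2$. Hence $\Lambda_\nu=\lambda(f_\nu(0))+c_\nu$ is finite, and
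$$p_{f_\nu}(0)\ge\Lambda_\nu,\qquad p_{f_\nu}\le6(\lambda\circ f_\nu+c_\nu),\qquad n_{f_\nu}\le\Lambda_\nu/\nu .$$
By Lemma \ref{gron}, $p_{f_\nu}\le C_r\Lambda_\nu$ on $\Delta_r$ for large $\nu$. If $\Lambda_\nu$ is unbounded, a subsequence is admissible, which contradicts the Main Lemma \ref{ML}.

If $\Lambda_\nu$ is bounded, then $f_\nu$ omits $D$ for large $\nu$, and the points $f_\nu(0)$ stay in a compact subset of $X\setminus\Sigma$. By (\ref{lip}) a subsequence converges to a holomorphic map $f:\C\to X$ with $f(0)\notin\Sigma$. Since the $u_\nu$ are locally bounded and $p_{f_\nu}(0)\ge1$, the map $f$ has values in $X^\circ$ and is nonconstant. By Hurwitz' theorem it omits $D$ or lies in $D$. This contradicts the assumption on $\Sigma$. \qed

\pf{Proof of Theorem \ref{main} (b)} We may assume that $\Lambda=n_f+\lambda(f(0))$ is finite. Part (a), applied to discs of radius $1/10$, gives $p_f\le C(\lambda\circ f+n_f)$ on $\Delta_{9/10}$. By Lemma \ref{gron},
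\begin{equation}\label{pbound}
p_f\le C\Lambda\quad\mbox{on }\Delta_{4/5}.
\end{equation}
So (\ref{lip}) holds on $\Delta_{3/4}$. By (\ref{frame}), $f^*\omega_X$ has a potential equal to $\varphi_f+O(1)$. Jensen's formula then gives
\begin{equation}\label{area}
\int_{\Delta_r}f^*\omega_X\le C(1+\Lambda r)\qquad(r\le1/2),
\end{equation}
which completes the proof. \qed

\pf{Proof of Theorem \ref{complete}} Put $U=X^\circ\setminus D$. By assumption we may take $\Sigma=X\setminus U$, the support of the Cartier divisor $D+\pi^*S$. Let $\lambda_0\ge1$ be minus the logarithm of the norm of its canonical section, for a smooth metric. Then $\lambda_0$ is an exhaustion of $U$, comparable to $\lambda$.

Let $f:\Delta\to U$ be holomorphic. Put $h=\lambda_0\circ f$, $\Lambda=h(0)$ and $\vartheta=f^*\omega_X$. By Theorem \ref{main} (b), $|f'(0)|\le C\Lambda$. So the Kobayashi pseudodistance $d_U$ dominates a multiple of the length distance of $\omega_X/\lambda_0^2$, and $U$ is hyperbolic.

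The Laplacian of $h$ is bounded in absolute value by $C\vartheta$. By Theorem \ref{main} (b) and (\ref{area}),
$$\vartheta(\Delta_r)\le C\min(\Lambda^2r^2,\,1+\Lambda r)\qquad(r\le1/2).$$
On $\Delta_{1/2}$ write $h=h_1+h_2$, where $h_1$ is harmonic with the boundary values of $h$, and $h_2$ is a Green potential. Integration by parts gives
$$|h_2(0)|\le C\int_{\Delta_{1/2}}\log\frac1{2|z|}\,\vartheta\le C\Lambda,\qquad
|dh_2(0)|\le C\int_{\Delta_{1/2}}\frac{\vartheta}{|z|}\le C\Lambda(1+\log\Lambda).$$
Since $h_1>0$, Harnack's inequality gives $|dh_1(0)|\le Ch_1(0)\le C\Lambda$. Thus
$$|dh(0)|\le Ch(0)(1+\log h(0)).$$
This holds for all discs in $U$, so the exhaustion $\log(1+\log\lambda_0)$ is Lipschitz for $d_U$. Hence bounded sets are relatively compact, and $d_U$ is complete. \qed

\pf{Proof of Corollary \ref{lang}} (a) The condition is clearly necessary. If it holds, the complement contains no entire curve, by the theorem of Siu--Yeung and Noguchi in the form of \cite{DL}, Theorem 5.1. The closure of the divisor in the smooth variety $\bar G$ is Cartier, so Theorem \ref{complete} applies.

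(b) By the same theorem, no entire curve omits $D$, and those in $D$ lie in $\Sigma$. So Theorems \ref{main} and \ref{complete} apply, and the first term of the estimate is Theorem \ref{main} (a). For the second, let $f:\Delta\to A\setminus D$ and $h=\lambda_D\circ f$. Since $\Sigma\subset D$, we have $\lambda\le C\lambda_D$. So by (\ref{pbound}) the Laplacian of $h$ is bounded by $Ch(0)$ on $\Delta_{1/2}$. The decomposition $h=h_1+h_2$ used above now gives $|dh(0)|\le Ch(0)$.

(c) Raise the equations of the $D_i$ to a common degree. They define a finite morphism $Y\to\pr^r$, and $Y\setminus\bigcup D_i$ is the preimage of the torus. Apply Theorem \ref{complete} with $D=0$. \qed

\subsection{Proof of Proposition \ref{ex}}

\pf{Proof for (a)} Let $\theta(z,y)$ be a theta function for $D$ on $\C\times\C^2$. Since $\theta(z,0)=0$, for $|y|\le1$ we have
$$\theta(z,y)=\theta_1(z)y_1+\theta_2(z)y_2+O\big(e^{C(1+|z|^2)}|y|^2\big).$$
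As $D$ is smooth, $\theta_1$ and $\theta_2$ have no common zero. By quasi-periodicity, $|\theta_1|+|\theta_2|\ge e^{-C(1+|z|^2)}$. By H\"ormander's theorem (\cite{Ho1}) there is an entire map $b=(b_1,b_2)$ with $\theta_1b_1+\theta_2b_2=1$ and $|b|\le e^{C(1+|z|^2)}$. So for small $\varepsilon>0$ and $|z|\le c\sqrt{\log(1/\varepsilon)}$ we have
$$\theta(z,\varepsilon b(z))=\varepsilon\big(1+O(\varepsilon e^{C(1+|z|^2)})\big)\ne0 .$$
The center of this disc has distance at most $C\varepsilon$ from $E_0\times\{0\}\subset\Sigma$, and at least $c\varepsilon$ from $D\supset\Sigma$. So $\lambda$ is comparable to $\log(1/\varepsilon)$ there. Rescaling to the unit disc gives (a).

\pf{Proof for (b)} Suppose that $U=A\setminus D$ is hyperbolically embedded in a projective compactification $\bar U$. This means that $\kappa_U$ dominates a hermitian metric on $\bar U$. By Lemma \ref{fin} we may assume $\bar U$ normal. Since $U$ is affine, its boundary is nonempty and of pure codimension one.

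Let $F$ be a boundary component. Near a general point of $F$ take coordinates $t_1,t_2,t_3$ with $F=\{t_1=0\}$. By equicontinuity, discs in $U$ centered near this point remain in the chart on a fixed smaller disc. So there $\kappa_U$ dominates a multiple of the Poincar\'e metric of $\Delta^*\times\Delta^2$. On the other hand, $\kappa_U$ is dominated by the Poincar\'e metrics of charts of the smooth pair $(A,D)$. Comparing volume forms, we get
$$\frac{|dt_1\wedge dt_2\wedge dt_3|^2}{|t_1|^2\log^2|t_1|}\ \le\ C\,\frac{{\rm vol}_A}{\|s_D\|^2}.$$
Hence a local generator of $K_A+D$ has a pole along $F$. Since $D$ is smooth, the only divisorial valuation with this property is that of $D$ itself.

So $\bar U$ and $A$ are isomorphic in codimension one. An ample divisor on $\bar U$ corresponds to a big divisor on $A$ with the same section ring, and big divisors on $A$ are ample. Therefore $\bar U=A$. But by (a), $U$ is not hyperbolically embedded in $A$. \qed

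\end{document}
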